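\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\END}{END}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}

\begin{document}

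\title[Blocks and semisimplicity]{Blocks and semisimplicity of cyclotomic quiver Hecke superalgebras of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonzero cyclotomic quiver Hecke superalgebra
$R^\Lambda_\alpha$ is a block. In the purely even case this settles the
indecomposability conjecture of Shan, Varagnolo and Vasserot. For an
arbitrary Cartan superdatum we determine, from the Dynkin diagram, all
ranks $n$ for which $R^\Lambda_n$ is semisimple. This extends a criterion
of Li and Shi for seven families of diagrams. As an application, we
classify the superblocks of cyclotomic Hecke--Clifford superalgebras for
arbitrary cyclotomic parameters.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Cyclotomic Hecke--Clifford superalgebras are the spin counterparts of
Ariki--Koike algebras. Brundan and Kleshchev \cite{BK1} split their module
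categories according to central characters and, for suitable parameters,
matched the pieces with the weight spaces of an integrable module of type
$A_{2l}^{(2)}$. Kang, Kashiwara and Tsuchioka \cite{KKT} then attached to
every Cartan superdatum and every dominant weight $\Lambda$ the graded
superalgebras
\[
 R^\Lambda_n=\bigoplus_{\hgt\alpha=n}R^\Lambda_\alpha .
\]
These include the cyclotomic Khovanov--Lauda--Rouquier algebras. Up to
Clifford factors and Morita superequivalence, they also include the
cyclotomic Hecke--Clifford superalgebras. By the work of Kang, Kashiwara
and Oh \cite{KKO1,KKO2}, the summand $R^\Lambda_\alpha$ categorifies the
weight space $L(\Lambda)_{\Lambda-\alpha}$.

Li and Shi \cite{LS} recently showed that a nonzero $R^\Lambda_\alpha$ is
semisimple exactly when its defect vanishes. Using multipartitions, they
converted this into explicit bounds on $n$ in types $A_e^{(1)}$,
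$C_e^{(1)}$, $A_{2e}^{(2)}$, $D_{e+1}^{(2)}$, $A_\infty$, $B_\infty$ and
$C_\infty$. They deduced that a Poincar\'e polynomial detects
semisimplicity of cyclotomic Hecke--Clifford superalgebras. In this paper
we remove the restriction on the type, and we determine the blocks outside
the semisimple range as well.

We work over an algebraically closed field $\K$. Its characteristic is
arbitrary if all vertices are even, and is not $2$ otherwise. Unless
stated otherwise, the Cartan superdatum and the polynomials $Q_{i,j}$
defining $R^\Lambda_\alpha$ are arbitrary. Our first result says that the
summands $R^\Lambda_\alpha$ never split further.

\begin{thm}\label{thm:blocks}
Suppose that $R^\Lambda_\alpha\ne0$. Then the supercenter of
$R^\Lambda_\alpha$ is nonnegatively graded, and its degree-zero part is
$\K$. Moreover, $R^\Lambda_\alpha$ is indecomposable as an ordinary
algebra.
\end{thm}

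In the purely even case, the assertion about degree zero is a conjecture
of Shan, Varagnolo and Vasserot \cite[\S3]{SVV}, called the
Indecomposability Conjecture in \cite{HS}. For symmetric Cartan matrices
in characteristic zero it was obtained in \cite{SVV} from the geometry of
quiver varieties; see also \cite{Hu} for the symmetric case. For
cyclotomic Hecke algebras, indecomposability is the block classification
of Lyle and Mathas \cite{LM} and Brundan \cite{Br}, and the whole center
is now known \cite{Br,HMSW}. Nonnegativity of the grading in the even case
is proved in \cite{SVV,HS}.

Our proof uses no geometry. The $\mathfrak{sl}_2$-relations and
biadjointness bound the endomorphisms of the induction bimodules, by a
recursion that we take from Cautis and Lauda \cite{CL}. They assume the
required property of the centers. We prove it by induction on the height,
and the new ingredient is a connectivity property of the weights lying
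just above a dominant weight (Proposition~\ref{prop:connected}).

To state the semisimplicity criterion, let ${\rm A}=(a_{ij})_{i,j\in I}$
be the Cartan matrix and $\nu_i$ the simple roots. Put
$\ell_i=\pair{h_i}{\Lambda}$ and $\supp\Lambda=\{i\mid\ell_i>0\}$. A
\emph{weak subdiagram} is a pair $X=(J,B)$, where $J\subseteq I$ is finite
and nonempty and $B=(b_{jk})_{j,k\in J}$ is an indecomposable generalized
Cartan matrix with $|b_{jk}|\le|a_{jk}|$. Thus one may delete vertices,
delete edges and lower multiplicities.

If $B$ is of finite type, let $(c_j)$ be the coefficients of its highest
short root, all roots being short in simply laced type. If $B$ is affine,
let $(c_j)$ be the coefficients of its minimal positive imaginary root. In
both cases put $\gamma_X=\sum_{j\in J}c_j\nu_j$. We call $X$
\emph{admissible} if it is of finite type and
$\sum_kb_{jk}c_k\le\ell_j$ for all $j\in J$. In Bourbaki's numbering of
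the vertices of $B$, this reads as follows.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c||c|c|c}
B&\text{condition}&\hgt\gamma_X&B&\text{condition}&\hgt\gamma_X\\\hline
A_1&\ell_1\ge2&1&E_6&\ell_2\ge1&11\\
A_k\ (k\ge2)&\ell_1,\ell_k\ge1&k&E_7&\ell_1\ge1&17\\
B_k\ (k\ge2)&\ell_1\ge1&k&E_8&\ell_8\ge1&29\\
C_k\ (k\ge3)&\ell_2\ge1&2k-2&F_4&\ell_4\ge1&8\\
D_k\ (k\ge4)&\ell_2\ge1&2k-3&G_2&\ell_1\ge1&3
\end{array}
\end{equation}
For affine $B$, the height of $\gamma_X$ is the Coxeter number of $B$.
Define
\begin{equation}\label{eq:N}
 N(\Lambda)=\min\Bigl\{\min_{X\text{ admissible}}\hgt\gamma_X,\
 \min_{X\text{ affine}}\bigl(\hgt\gamma_X+\dist(J,\supp\Lambda)\bigr)\Bigr\},
\end{equation}
where distances are taken in the Dynkin diagram of ${\rm A}$ and
$\min\emptyset=\infty$.

We say that $\Lambda$ is \emph{of finite type} if the connected components
of $I$ that meet $\supp\Lambda$ form a finite diagram of finite type. In
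that case let $H(\Lambda)=\sum_h\pair h\Lambda$, summed over the positive
coroots $h$ of this diagram.

\begin{thm}\label{thm:semisimple}
For every Cartan superdatum, every $\Lambda\in P^+$ and every $n\ge0$, the
following conditions are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $R_n^\Lambda$ is semisimple (possibly zero);
\item $n<N(\Lambda)$, or $\Lambda$ is of finite type and
$n>H(\Lambda)-N(\Lambda)$.
\end{enumerate}
\end{thm}

This contains the criterion of \cite[\S6]{LS}, and with it the earlier
criteria in \cite{Mat,Sp,Shi}. It also covers all finite types, the
remaining affine types and all indefinite types. The proof starts from the
zero-defect criterion of \cite{LS}. In place of multipartitions, we
classify the minimal differences between dominant weights
(Theorem~\ref{thm:covers}). Such a classification is due to Stembridge
\cite{St} in finite type and to Roy \cite{Roy} in affine type. Our
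argument applies uniformly to all types.

Finally, let $\cH^f(n)$ be a cyclotomic Hecke--Clifford superalgebra with
Hecke parameter $q$, where $q^4\ne1$, and let $\Lambda_f$ be its dominant
weight. The eigenvalues of the elements $X_k+X_k^{-1}$ give a
decomposition $\cH^f(n)=\bigoplus_\alpha\cH^f_\alpha$, recalled in
Section~\ref{sec:HC}.

\begin{thm}\label{thm:HC}
Let $n\ge1$, and let the cyclotomic parameters be arbitrary.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The superblocks of $\cH^f(n)$ are the $\cH^f_\alpha$ for which
$\hgt\alpha=n$ and $\Lambda_f-\alpha$ is a weight of $L(\Lambda_f)$. In
particular, two simple supermodules lie in the same superblock if and only
if every symmetric polynomial in $X_1+X_1^{-1},\dots,X_n+X_n^{-1}$ acts on
them by the same scalar.
\item The superblock $\cH^f_\alpha$ is a simple superalgebra if and only
if $\Lambda_f-\alpha\in W\Lambda_f$. All superblocks are simple if and
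only if $n<N(\Lambda_f)$.
\end{enumerate}
\end{thm}

The last assertion is the semisimplicity theorem of \cite[\S7]{LS} in a
different form. Part (1) extends it to a description of the blocks for all
parameters, and is the analogue of the theorem of Lyle and Mathas. The
degenerate version is Remark~\ref{rem:degenerate}; for odd level it also
follows from Ruff's description of the center \cite{Ruff}.

The paper is arranged as follows. Section~\ref{sec:prelim} states the
results that we quote. Section~\ref{sec:blocks} proves
Theorem~\ref{thm:blocks}. Section~\ref{sec:covers} treats differences of
dominant weights, and Section~\ref{sec:ss} deduces
Theorem~\ref{thm:semisimple}. Section~\ref{sec:HC} proves
Theorem~\ref{thm:HC}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cartan superdata and weights}
A Cartan superdatum consists of a symmetrizable generalized Cartan matrix
${\rm A}=(a_{ij})_{i,j\in I}$, a weight lattice $P$ with simple roots
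$\nu_i$ and simple coroots $h_i$, and a parity function
${\rm p}:I\to\Z_2$. Here $\pair{h_i}{\nu_j}=a_{ij}$, and $a_{ij}$ is even
whenever $i$ is odd. The invariant form satisfies
$(\nu_i\mid\lambda)=d_i\pair{h_i}\lambda$ with $d_i\in\Z_{>0}$. We write
$W$ for the Weyl group, $P^+$ for the dominant weights, and
$Q^+=\sum_i\Z_{\ge0}\nu_i$. The notation $\gamma\le\alpha$ means
$\alpha-\gamma\in Q^+$. The set $I$ may be infinite, since a statement
about a fixed $\alpha\in Q^+$ can be checked on a finite subdiagram
containing $\supp\alpha$.

Fix $\Lambda\in P^+$, and let $\wt(\Lambda)$ be the set of weights of the
integrable module $L(\Lambda)$. For $\lambda=\Lambda-\alpha$, we call
$\hgt\alpha$ the \emph{depth} of $\lambda$ and put
$\df(\lambda)=(\Lambda\mid\alpha)-\frac12(\alpha\mid\alpha)$. Then
\begin{equation}\label{eq:def-step}
 \df(\lambda-t\nu_i)=\df(\lambda)+d_i\,t\,(\pair{h_i}\lambda-t)
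 \qquad(t\in\Z).
\end{equation}
In particular, the defect is $W$-invariant.

\begin{lem}\cite[\S\S3.6, 11.1, 11.2]{Kac}\label{lem:weights}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The set $\wt(\Lambda)$ is $W$-stable and meets each line
$\lambda+\Z\nu_i$ in a finite set. Let $\lambda\in\wt(\Lambda)$. If
$\pair{h_i}\lambda>0$, then $\lambda-\nu_i\in\wt(\Lambda)$. If
$\lambda\ne\Lambda$, then $\lambda+\nu_j\in\wt(\Lambda)$ for some $j$.
\item Let $\alpha\in Q^+$. If $\Lambda-\alpha\in\wt(\Lambda)$, then every
connected component of $\supp\alpha$ meets $\supp\Lambda$. The converse
holds when $\Lambda-\alpha$ is dominant.
\end{enumerate}
\end{lem}

\subsection{Cyclotomic quiver Hecke superalgebras}
Let $\alpha\in Q^+$ have height $n$. The quiver Hecke superalgebra
$R_\alpha$ is generated by $x_1,\dots,x_n$, $\tau_1,\dots,\tau_{n-1}$ and
orthogonal idempotents $e(\mathbf i)$ with sum $1$, indexed by the words
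$\mathbf i\in I^n$ with $\sum_k\nu_{i_k}=\alpha$. The element
$x_ke(\mathbf i)$ has degree $2d_{i_k}$ and parity ${\rm p}(i_k)$. The
element $\tau_ke(\mathbf i)$ has degree $-(\nu_{i_k}\mid\nu_{i_{k+1}})$
and parity ${\rm p}(i_k){\rm p}(i_{k+1})$. The relations are those of
\cite[Definition~3.1]{KKT}, reproduced in \cite[\S2.4]{LS}. We use them
only through the results quoted in this section.

The quotient of $R_\alpha$ by the elements $x_1^{\ell_{i_1}}e(\mathbf i)$
is $R^\Lambda_\alpha$. We write $R[\Lambda-\alpha]=R^\Lambda_\alpha$, and
$R[\lambda]=0$ if $\Lambda-\lambda\notin Q^+$.

\begin{prop}\cite[\S\S6, 7, 10]{KKO1}\label{prop:KKO}
The algebra $R[\lambda]$ is finite-dimensional, and it is nonzero if and
only if $\lambda\in\wt(\Lambda)$. Every simple $R[\lambda]$-module is
isomorphic to its twist by the parity automorphism
$a\mapsto(-1)^{{\rm p}(a)}a$.
\end{prop}

\begin{prop}\cite[\S4.1]{LS}\label{prop:defect}
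For $\lambda\in\wt(\Lambda)$ one has $\df(\lambda)\ge0$. The algebra
$R[\lambda]$ is semisimple if and only if $\df(\lambda)=0$, if and only if
$\lambda\in W\Lambda$.
\end{prop}

\subsection{Induction and restriction bimodules}
Let $\cB(\mu,\lambda)$ be the category of finite-dimensional graded
$(R[\mu],R[\lambda])$-superbimodules. We denote tensor products over the
algebras $R[\lambda]$ by juxtaposition and the regular bimodule
$R[\lambda]$ by $1_\lambda$. The parity shift is $\Pi$, the upward degree
shift is $v$, and $v_i=v^{d_i}$.

Let $\HOM(M,N)$ be the graded space spanned by the homogeneous linear maps
$g:M\to N$, of either parity, such that
$g(amb)=(-1)^{{\rm p}(g){\rm p}(a)}ag(m)b$. Graded dimensions $\dim_v$
ignore parity. Hence $\dim_v\HOM(M,N)$ is unchanged when $\Pi$ is applied
to $M$ or to $N$, and
\[
 \dim_v\HOM(v^aM,v^bN)=v^{b-a}\dim_v\HOM(M,N).
\]
Evaluation at $1$ identifies $\END(1_\lambda)$ with the supercenter
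$Z_\lambda$ of $R[\lambda]$.

For $\lambda=\Lambda-\alpha$, let $e(\alpha,i)\in R[\lambda-\nu_i]$ be the
sum of the $e(\mathbf i)$ with last letter $i$. Appending $i$ to words
gives a unital homomorphism from $R[\lambda]$ to
$e(\alpha,i)R[\lambda-\nu_i]e(\alpha,i)$. Put
\begin{align*}
 F_i1_\lambda&=R[\lambda-\nu_i]e(\alpha,i)\in\cB(\lambda-\nu_i,\lambda),\\
 E_i1_{\lambda-\nu_i}&=e(\alpha,i)R[\lambda-\nu_i]\in\cB(\lambda,\lambda-\nu_i).
\end{align*}
The next two results are usually stated for the corresponding tensor
functors. Evaluating on the regular module gives the bimodule form.

\begin{prop}\cite[\S9]{KKO1}\label{prop:sl2}
Put $k=\pair{h_i}\lambda$. After suitable parity shifts of the displayed
summands, there are even degree-zero isomorphisms
\begin{align}
 E_iF_j1_\lambda&\cong v^{-(\nu_i\mid\nu_j)}F_jE_i1_\lambda
   &&(i\ne j),\label{eq:mixed}\\
 E_iF_i1_\lambda&\cong v_i^{-2}F_iE_i1_\lambda\oplus
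   \bigoplus_{s=0}^{k-1}v_i^{2s}1_\lambda&&(k\ge0),\label{eq:plus}\\
 v_i^{-2}F_iE_i1_\lambda&\cong E_iF_i1_\lambda\oplus
   \bigoplus_{s=1}^{-k}v_i^{-2s}1_\lambda&&(k\le0).\label{eq:minus}
\end{align}
\end{prop}

\begin{prop}\label{prop:adjoint}
Put $F=F_i1_\lambda$, $E=E_i1_{\lambda-\nu_i}$ and
$D=2d_i(\pair{h_i}\lambda-1)$. For some $s\in\Z_2$ there are adjunctions
\[
 F\dashv E,\qquad v^{-D}\Pi^sE\dashv F,
\]
whose units and counits are even bimodule maps of degree zero.
\end{prop}

The first adjunction is that of induction and restriction. The second is
due to Kashiwara \cite{Kas} in the even case. In general it is
\cite[Proposition~6.2]{BE}, applied as in \cite[\S16]{BK2}; the shift
above is recorded in \cite[\S2.5]{LS}.

\section{Supercenters and blocks}\label{sec:blocks}

\subsection{A trace on bimodules}
For $M\in\cB(\lambda,\lambda)$ put $T(M)=\dim_v\HOM(1_\lambda,M)$. Set
\[
 z(\lambda)=T(1_\lambda)=\dim_vZ_\lambda,\qquad
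 y_i(\lambda)=\dim_v\END(F_i1_\lambda).
\]

\begin{lem}\label{lem:trace}
We have $y_i(\lambda)=T(E_iF_i1_\lambda)$. For every
$Y\in\cB(\lambda,\lambda-\nu_i)$,
\begin{equation}\label{eq:rotate}
 T(F_iY)=v_i^{2(\pair{h_i}\lambda-1)}\,T(YF_i1_\lambda).
\end{equation}
\end{lem}

\begin{proof}
Use the notation of Proposition~\ref{prop:adjoint}. Composition with the
unit $1_\lambda\to EF$ gives graded isomorphisms
\[
 \HOM(F,F)\cong\HOM(1_\lambda,EF),\qquad
 \HOM(E,Y)\cong\HOM(1_\lambda,YF).
\]
The unit of the second adjunction gives
$\HOM(v^{-D}\Pi^sE,Y)\cong\HOM(1_{\lambda-\nu_i},FY)$. Now take graded
dimensions.
\end{proof}

The following recursion is modelled on \cite[\S3]{CL}.

\begin{lem}\label{lem:recursion}
If $k=\pair{h_i}\lambda\ge0$, then
\[
 y_i(\lambda)=(1+v_i^2+\dots+v_i^{2k-2})\,z(\lambda)
   +v_i^{2k}\,y_i(\lambda+\nu_i).
\]
\end{lem}

\begin{proof}
Apply $T$ to \eqref{eq:plus}. By \eqref{eq:rotate} at the weight
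$\lambda+\nu_i$, with $Y=E_i1_\lambda$, we have
$T(F_iE_i1_\lambda)=v_i^{2k+2}y_i(\lambda+\nu_i)$.
\end{proof}

The next statement is suggested by the derived equivalences of
\cite{CR,BK2}. We need only graded dimensions, and for these there is a
direct proof.

\begin{prop}\label{prop:W}
For $\lambda\in\wt(\Lambda)$ and $i\in I$, we have
$z(s_i\lambda)=z(\lambda)$.
\end{prop}

\begin{proof}
We may assume that $k=\pair{h_i}\lambda>0$. Put $\lambda'=\lambda-k\nu_i$,
and let $\mu,\mu'$ run over the finite set
$(\lambda+\Z\nu_i)\cap\wt(\Lambda)$. Take the direct sum of the split
Grothendieck groups of the categories $\cB(\mu,\mu')$, impose
$[\Pi M]=[M]$, and extend scalars from $\Z[v^{\pm1}]$ to $\mathbb Q(v)$.
Under the tensor product this is a $\mathbb Q(v)$-algebra $\cK$ with
identity $\sum_\mu1_\mu$. The function $T$ extends linearly to each
$1_\mu\cK1_\mu$, and \eqref{eq:rotate} holds by linearity for elements $Y$
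of $\cK$ with the appropriate weights. Put
\[
 \mathsf f=\sum_\mu[F_i1_\mu],\qquad
 \mathsf e=\sum_\mu v_i^{-\pair{h_i}\mu-1}[E_i1_\mu].
\]
For $m=\pair{h_i}\mu$, equations \eqref{eq:plus} and \eqref{eq:minus} give
\[
 (\mathsf{ef}-\mathsf{fe})1_\mu
 =v_i^{1-m}\,\frac{1-v_i^{2m}}{1-v_i^2}\,1_\mu
 =\frac{v_i^m-v_i^{-m}}{v_i-v_i^{-1}}\,1_\mu .
\]
Left multiplication therefore makes $\cK$ a
$U_{v_i}(\mathfrak{sl}_2)$-module with weight spaces $1_\mu\cK$. It has
finitely many weights, so it is a sum of finite-dimensional simple
modules. Consequently $\mathsf f^k:1_\lambda\cK\to1_{\lambda'}\cK$ is
bijective.

Choose $b\in1_\lambda\cK1_{\lambda'}$ with $\mathsf f^kb=1_{\lambda'}$.
Then $\mathsf f^k(b\mathsf f^k1_\lambda)=\mathsf f^k1_\lambda$, so
$b\mathsf f^k1_\lambda=1_\lambda$ by injectivity. Apply \eqref{eq:rotate}
$k$ times, at the weights $\lambda-s\nu_i$ for $s=k-1,\dots,0$. The
exponents of $v_i$ add up to $\sum_{s=0}^{k-1}2(k-2s-1)=0$. Hence
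\[
 z(\lambda')=T(\mathsf f^kb)=T(b\mathsf f^k1_\lambda)=z(\lambda).\qedhere
\]
\end{proof}

\subsection{Weights above a dominant weight}
In this subsection $\mu=\Lambda-\alpha\in\wt(\Lambda)$ is dominant and
$\alpha\ne0$. The first lemma adapts an argument from
\cite[\S\S5.3, 11.2]{Kac}.

\begin{lem}\label{lem:descent}
If $0\ne\gamma\in Q^+$ and $\gamma\le\alpha$, then
$\pair{h_k}{\mu+\gamma}>0$ for some $k\in\supp\gamma$.
\end{lem}

\begin{proof}
Put $K=\supp\gamma$ and $\beta=\alpha-\gamma$. Suppose that
$\pair{h_k}{\mu+\gamma}\le0$ for all $k\in K$. Since $\mu$ is dominant,
$\pair{h_k}\gamma\le0$ for $k\in K$. The same inequality holds trivially
for $k\notin K$. Thus $(\beta\mid\gamma)\le0$, while
\[
 0\ge(\mu+\gamma\mid\gamma)=(\Lambda\mid\gamma)-(\beta\mid\gamma).
\]
It follows that $(\Lambda\mid\gamma)=0$ and $(\beta\mid\gamma)=0$.

The first equality says that $K$ misses $\supp\Lambda$. The second says
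that $\pair{h_k}\gamma=0$ for all $k\in\supp\beta$. Since
$\supp\alpha\setminus K\subseteq\supp\beta$, no vertex of
$\supp\alpha\setminus K$ is adjacent to $K$. So $K$ is a union of
connected components of $\supp\alpha$. This contradicts
Lemma~\ref{lem:weights}(2).
\end{proof}

\begin{defn}
Let $\Gamma_\mu$ be the graph with vertex set
$\{i\in I\mid\mu+\nu_i\in\wt(\Lambda)\}$, in which distinct vertices $i,j$
are joined when $\mu+\nu_i+\nu_j\in\wt(\Lambda)$.
\end{defn}

\begin{prop}\label{prop:connected}
The graph $\Gamma_\mu$ is connected.
\end{prop}

\begin{proof}
Let $U$ be the set of nonzero $\gamma\in Q^+$ with
$\mu+\gamma\in\wt(\Lambda)$. Each such $\gamma$ satisfies
$\gamma\le\alpha$. A \emph{descent} from $\gamma$ to $i$ is a sequence
$\gamma=\gamma_m,\gamma_{m-1},\dots,\gamma_1=\nu_i$ in $U$ in which each
$\gamma_{t+1}-\gamma_t$ is a simple root. By Lemmas~\ref{lem:descent} and
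\ref{lem:weights}(1), every $\gamma\in U$ has a descent.

We show by induction on $m=\hgt\gamma$ that all descents from $\gamma$ end
in one component $C(\gamma)$ of $\Gamma_\mu$. For $m\le2$ this follows
from the definition of $\Gamma_\mu$. Let $m\ge3$, and choose $k$ as in
Lemma~\ref{lem:descent}. Then $\gamma-\nu_k\in U$. Suppose also that
$\gamma-\nu_l\in U$ with $l\ne k$. Since
\[
 \pair{h_k}{\mu+\gamma-\nu_l}\ge\pair{h_k}{\mu+\gamma}>0,
\]
we have $\gamma-\nu_l-\nu_k\in U$. Therefore
\[
 C(\gamma-\nu_l)=C(\gamma-\nu_l-\nu_k)=C(\gamma-\nu_k),
\]
which completes the induction.

Finally, let $i$ be any vertex of $\Gamma_\mu$. By
Lemma~\ref{lem:weights}(1), we can pass from $\mu+\nu_i$ to $\Lambda$
inside $\wt(\Lambda)$ by adding simple roots. This gives a descent from
$\alpha$ to $i$, so $i\in C(\alpha)$.
\end{proof}

For a vertex $i$ of $\Gamma_\mu$, put $e_i=e(\alpha-\nu_i,i)\in R[\mu]$.
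For all other $i\in\supp\alpha$ this idempotent vanishes, because
$R[\mu+\nu_i]=0$. Hence
\begin{equation}\label{eq:sum}
 1=\sum_{i\in\Gamma_\mu}e_i,\qquad F_i1_{\mu+\nu_i}=R[\mu]e_i .
\end{equation}

\begin{lem}\label{lem:link}
If $i$ and $j$ are joined in $\Gamma_\mu$, then at least one of
$e_iR[\mu]e_j$ and $e_jR[\mu]e_i$ is nonzero.
\end{lem}

\begin{proof}
Put $\lambda=\mu+\nu_i+\nu_j$. By Lemma~\ref{lem:descent}, after
interchanging $i$ and $j$ if necessary, $\pair{h_j}\lambda>0$. Below,
direct summands are taken up to shifts.

Let $M=E_i1_{\lambda-\nu_i}$. If $\pair{h_i}\lambda>0$, then $1_\lambda$
is a summand of $MF_i1_\lambda$ by \eqref{eq:plus}. Otherwise
$\pair{h_i}{\lambda-\nu_i}<0$, and $1_{\lambda-\nu_i}$ is a summand of
$F_iM$ by \eqref{eq:minus}. Both $\lambda$ and $\lambda-\nu_i$ belong to
$\wt(\Lambda)$, so $M\ne0$ in either case.

Since $\pair{h_j}\lambda>0$, equation \eqref{eq:plus} shows that $M$ is a
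summand of $E_jF_jM$. Hence $F_jM\ne0$. By \eqref{eq:mixed}, $F_jM$ is a
shift of $E_iF_j1_{\mu+\nu_j}=e_iR[\mu]e_j$.
\end{proof}

\subsection{Indecomposability}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
We prove that
\begin{equation}\label{eq:claim}
 z(\mu)\in1+v\Z_{\ge0}[v]\qquad(\mu\in\wt(\Lambda))
\end{equation}
by induction on the depth of $\mu$. It holds for $\mu=\Lambda$, since
$R[\Lambda]=\K$.

\smallskip\noindent\textbf{Case 1: $\mu$ is not dominant.}
Choose $i$ with $\pair{h_i}\mu<0$. Then $s_i\mu$ has smaller depth, and
Proposition~\ref{prop:W} applies.

\smallskip\noindent\textbf{Case 2: $\mu\ne\Lambda$ is dominant.}
Let $i\in\Gamma_\mu$. For $s\ge1$ we have $\pair{h_i}{\mu+s\nu_i}\ge2$.
By induction, $z(\mu+s\nu_i)$ is zero or lies in $1+v\Z_{\ge0}[v]$, and it
is nonzero for $s=1$. Also $y_i(\mu+s\nu_i)=0$ for large $s$. Iterating
Lemma~\ref{lem:recursion} gives
\[
 y_i(\mu+\nu_i)\in1+v\Z_{\ge0}[v].
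\]
Thus $\END(F_i1_{\mu+\nu_i})$ is nonnegatively graded, and its degree-zero
part consists of the scalars.

Left multiplication by a supercentral element is a superbimodule
endomorphism of $R[\mu]e_i$. By \eqref{eq:sum}, we obtain a
degree-preserving injection
\[
 Z_\mu\hookrightarrow\bigoplus_{i\in\Gamma_\mu}\END(F_i1_{\mu+\nu_i}).
\]
So $Z_\mu$ is nonnegatively graded. An element $u\in Z_\mu$ of degree zero
acts on each $R[\mu]e_i$ by a scalar $t_i$. For $x\in e_iR[\mu]e_j$ we get
\[
 t_jx=ux=(ue_i)x=t_ix.
\]
By Lemma~\ref{lem:link} and Proposition~\ref{prop:connected}, all the
$t_i$ are equal. Hence $u$ is a scalar. This proves \eqref{eq:claim}.

\smallskip
It remains to consider ordinary blocks. By Proposition~\ref{prop:KKO}, the
parity automorphism fixes every simple module up to isomorphism, so it
fixes every block idempotent. Block idempotents are therefore even, and
they lie in $Z_\mu$. By \eqref{eq:claim}, the finite-dimensional algebra
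$Z_\mu$ is local. So $R[\mu]$ has one block.
\end{proof}

\begin{rem}
Taking the supercenter commutes with field extensions, and an algebra
that decomposes over a field also decomposes over its algebraic closure.
Theorem~\ref{thm:blocks} therefore holds over every field of the permitted
characteristic.
\end{rem}

As a consequence, the Frobenius form studied in \cite{LS} is determined up
to a scalar by its degree, its parity and its Nakayama automorphism.

\begin{cor}
Let $t$ be a homogeneous Frobenius form on $R^\Lambda_\alpha\ne0$, with
Nakayama automorphism $\mathtt N$. Let $t'$ be a linear form of the same
degree and parity such that $t'(ab)=t'(b\mathtt N(a))$ for all $a,b$. Then
$t'\in\K t$.
\end{cor}

\begin{proof}
We have $t'(a)=t(ua)$ for some even element $u$ of degree zero. Then
$t(uab)=t(ub\mathtt N(a))=t(aub)$ for all $a,b$. So $u$ is central, and
$u\in\K$ by Theorem~\ref{thm:blocks}.
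\end{proof}

\section{Minimal differences of dominant weights}\label{sec:covers}

The goal of this section is the following theorem.

\begin{thm}\label{thm:covers}
Let $\Lambda\in P^+$. If $X$ is an admissible or affine weak subdiagram,
then $\Lambda-\gamma_X$ is dominant. Conversely, if $0\ne\alpha\in Q^+$
and $\Lambda-\alpha$ is dominant, then $\gamma_X\le\alpha$ for some such
$X$.
\end{thm}

We minimize not only $\alpha$, but also the Cartan matrix and the weight.

\begin{defn}
A \emph{configuration} is a quadruple $(J,B,\ell,c)$. Here $J$ is a finite
nonempty set, $B=(b_{jk})$ is a generalized Cartan matrix indexed by $J$,
$\ell\in\Z_{\ge0}^J$ and $c\in\Z_{>0}^J$, and the vector $\sigma=\ell-Bc$
is required to be nonnegative. With $m_{jk}=-b_{jk}$ for $j\ne k$, this
requirement is
\begin{equation}\label{eq:slack}
 \sigma_j=\ell_j-2c_j+\sum_{k\ne j}m_{jk}c_k\ge0\qquad(j\in J).
\end{equation}
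We write $(J',B',\ell',c')\preceq(J,B,\ell,c)$ if $J'\subseteq J$ and
$m'_{jk}\le m_{jk}$, $\ell'_j\le\ell_j$, $c'_j\le c_j$ for all distinct
$j,k\in J'$ and all $j\in J'$, respectively.
\end{defn}

Only finitely many configurations lie below a given one. Suppose that
$(J,B,\ell,c)$ is minimal. Then $B$ is indecomposable, because each
connected component gives a configuration. Restricting to the support of
an integer vector $x$ with $0\le x\le c$ and $x\ne0$, we also see that
\begin{equation}\label{eq:minimal}
 (\ell-Bx)_j\ge0\ \text{ for all }j\in\supp x
 \quad\Longrightarrow\quad x=c.
\end{equation}

Step~3 below is inspired by Ovsienko's argument for critical quadratic
forms; see \cite[\S1.0]{Ri}.

\begin{prop}\label{prop:slack}
A minimal configuration satisfies $Bc=\ell$.
\end{prop}

\begin{proof}
We must show that $\sigma=0$.

\smallskip\noindent\textbf{Step 1. Reduction to a rooted tree.}
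Each of the following is a configuration with all $c_j=1$ and with
$\sigma=0$:
\begin{enumerate}[label=(\alph*)]
\item one vertex with $\ell=2$;
\item a cycle of simple edges with $\ell=0$;
\item a path with at least two vertices, in which each endpoint $j$, with
neighbour $k$, has $(\ell_j,m_{jk})=(1,1)$ or $(0,2)$, while the other
entries of $\ell$ are $0$ and the other nonzero $m_{jk}$ are $1$.
\end{enumerate}
If one of these lies below our configuration, it equals our configuration
and we are done. Assume that none does. Then the graph of $B$ is a tree,
and $\ell$ is zero or a unit vector.

Since the graph is a tree, there are positive rational numbers $d_j$ with
$d_jm_{jk}=d_km_{kj}$. In this proof $d_j$ refers to $B$. Choose a root
$r\in J$ as follows: if $\ell\ne0$, take $\ell_r=1$; if $\ell=0$, take
$d_r$ minimal. Rescale so that $d_r=1$. For $u\ne r$, let $u^-$ be the
neighbour of $u$ on the path to $r$.

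We claim that $m_{uu^-}=1$ for all $u\ne r$. Suppose that $m_{uu^-}\ge2$.
If $\ell_r=1$, the path from $r$ to $u$ yields a configuration (c). If
$\ell=0$, then
\[
 1\le d_u=\prod_w\frac{m_{w^-w}}{m_{ww^-}},
\]
where $w\ne r$ runs over the path from $r$ to $u$. So $m_{w^-w}\ge2$ for
some such $w$, and the path from $w^-$ to $u$ yields a configuration (c).
This proves the claim. It follows that $d_u=m_{u^-u}d_{u^-}$, so all $d_u$
are integers.

\smallskip\noindent\textbf{Step 2. A bound on $\sigma$.}
We have
\begin{equation}\label{eq:neighbour}
 \sigma_j<c_k\qquad\text{whenever $j$ and $k$ are adjacent.}
\end{equation}
Indeed, if $m_{jk}\ge2$, lower $m_{jk}$ by one. If $m_{jk}=1$, delete the
component of $J\setminus\{j\}$ containing $k$. Either operation lowers
$\sigma_j$ by $c_k$ and changes no other remaining entry of $\sigma$. If
$\sigma_j\ge c_k$, the result is a smaller configuration.

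\smallskip\noindent\textbf{Step 3. A quadratic inequality.}
For $x\in\Z^J$, define the integer
\[
 \Delta(x)=\sum_jd_j\ell_jx_j-\frac12\sum_{j,k}d_jb_{jk}x_jx_k .
\]
If $\varepsilon_j$ denotes the $j$th unit vector, then
\begin{equation}\label{eq:Delta}
 \Delta(x)-\Delta(x-\varepsilon_j)=d_j\bigl((\ell-Bx)_j+1\bigr),\qquad
 2\Delta(c)=\sum_kd_kc_k(\ell_k+\sigma_k).
\end{equation}
Let $0\le x\le c$ with $x\ne c$. We claim that $\Delta(x)\le0$, and that
$\Delta(x)\le-1$ if $\ell=0$ and $x\ne0$.

Take a minimal counterexample $x$. It is nonzero. If $\ell=0$, it is not a
unit vector, since then $\Delta(\varepsilon_j)=-d_j$. By minimality,
$\Delta(x-\varepsilon_j)<\Delta(x)$ for every $j\in\supp x$. By
\eqref{eq:Delta}, $(\ell-Bx)_j\ge0$ for these $j$. This contradicts
\eqref{eq:minimal} and proves the claim.

Apply the claim to $x=c-\varepsilon_j$. When $\ell=0$ this vector is
nonzero, by \eqref{eq:slack}. For every $j\in J$ we obtain
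\begin{equation}\label{eq:key}
 \sum_kd_kc_k(\ell_k+\sigma_k)\le
 \begin{cases}2d_j(\sigma_j+1),&\ell\ne0,\\
 2d_j(\sigma_j+1)-2,&\ell=0.\end{cases}
\end{equation}

\smallskip\noindent\textbf{Step 4. The case $\ell\ne0$.}
Here $\sigma_r=0$, since otherwise $\ell_r$ could be lowered to $0$.
Taking $j=r$ in \eqref{eq:key} gives
\[
 c_r+\sum_kd_kc_k\sigma_k\le2.
\]
So it suffices to exclude $c_r=1$.

Suppose that $c_r=1$. Among the vertices joined to $r$ by a path on which
$c$ is identically $1$, choose $u$ farthest from $r$. Then $\sigma_u=0$:
this is known if $u=r$, and otherwise it follows from \eqref{eq:neighbour}
because $c_{u^-}=1$. In \eqref{eq:slack} for $u$, the term $\ell_r$ (if
$u=r$) or the term $m_{uu^-}c_{u^-}$ (if $u\ne r$) equals $1$. Hence
\[
 \sum_{w:\,w^-=u}m_{uw}c_w=1 .
\]
Thus some $w$ with $w^-=u$ has $c_w=1$, contrary to the choice of $u$.

\smallskip\noindent\textbf{Step 5. The case $\ell=0$.}
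Suppose that $\Sigma=\sum_kd_kc_k\sigma_k$ is positive. Taking $j=r$ in
\eqref{eq:key} gives $c_r\sigma_r\le\Sigma\le2\sigma_r$. Hence
$\sigma_r\ge1$ and $c_r\le2$.

Let $u$ be any neighbour of $r$. By \eqref{eq:neighbour},
$c_u\ge\sigma_r+1$. On the other hand,
$d_uc_u\sigma_u\le\Sigma-c_r\sigma_r\le\sigma_r$. So $\sigma_u=0$. Since
$d_u=m_{ru}$, taking $j=u$ in \eqref{eq:key} gives
\begin{equation}\label{eq:last}
 c_r\sigma_r\le2m_{ru}-2 .
\end{equation}
In particular, $m_{ru}\ge2$. Now \eqref{eq:slack} for $r$ reads
\[
 2c_r+\sigma_r=\sum_{u:\,u^-=r}m_{ru}c_u .
\]
If $c_r=1$, this gives $2+\sigma_r\ge2(\sigma_r+1)$, which is impossible.
If $c_r=2$, then $m_{ru}\ge\sigma_r+1$ by \eqref{eq:last}. Hence
$4+\sigma_r\ge(\sigma_r+1)^2$, and so $\sigma_r=1$. Then $5$ is a sum of
products $m_{ru}c_u$ in which both factors are at least $2$. This is also
impossible. Therefore $\sigma=0$.
\end{proof}

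\begin{proof}[Proof of Theorem~\ref{thm:covers}]
Let $X=(J,B)$ be admissible or affine. For $j\in J$ we have
$\pair{h_j}{\gamma_X}\le\sum_kb_{jk}c_k\le\ell_j$, and for $j\notin J$ we
have $\pair{h_j}{\gamma_X}\le0$. So $\Lambda-\gamma_X$ is dominant.

For the converse, the restrictions of ${\rm A}$, $\Lambda$ and $\alpha$ to
$\supp\alpha$ form a configuration. Choose a minimal configuration
$(J,B,\ell',c)$ below it. Then $X=(J,B)$ is a weak subdiagram and
$\sum_jc_j\nu_j\le\alpha$. By Proposition~\ref{prop:slack}, $Bc=\ell'$.

If $\ell'=0$, then $B$ is affine by \cite[Theorem~4.3]{Kac}. The vector
$c$ is a multiple of the minimal positive imaginary root, and it equals
that root by \eqref{eq:minimal}.

If $\ell'\ne0$, then $B$ is of finite type by the same theorem, and $c$ is
a nonzero dominant element of its root lattice. Apply
Lemma~\ref{lem:weights} to $B$ and the highest weight $c$. Then $0$ is a
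weight, hence so is some simple root, and hence so is a dominant root.
Therefore $c\ge\theta$, where $\theta$ is the highest short root. Since
$\ell'-B(c-\theta)=B\theta\ge0$, condition \eqref{eq:minimal} forces
$c-\theta=0$. Finally $(B\theta)_j=\ell'_j\le\ell_j$, so $X$ is
admissible.
\end{proof}

\section{The semisimplicity criterion in arbitrary type}\label{sec:ss}

By Propositions~\ref{prop:KKO} and \ref{prop:defect}, $R_n^\Lambda$ fails
to be semisimple exactly when $\wt(\Lambda)$ contains a weight of depth
$n$ and positive defect. We first find the least such depth.

\begin{prop}\label{prop:first}
The least depth of a weight of positive defect in $\wt(\Lambda)$ is
$N(\Lambda)$. If there is no such weight, then $N(\Lambda)=\infty$.
\end{prop}

\begin{proof}
Let $\Lambda-\alpha$ be a weight of positive defect and least depth. It is
dominant, since otherwise a simple reflection would lower its depth. By
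Theorem~\ref{thm:covers}, $\gamma_X\le\alpha$ for some admissible or
affine $X=(J,B)$. If $X$ is admissible, then $\hgt\alpha\ge N(\Lambda)$.
If $X$ is affine, Lemma~\ref{lem:weights}(2) provides a path from
$\supp\Lambda$ to $J$ inside $\supp\alpha$. At least
$\dist(J,\supp\Lambda)$ of its vertices lie outside $J$. So
$\hgt\alpha\ge N(\Lambda)$ again.

It remains to realize each finite value in \eqref{eq:N}. Suppose that
$\supp\alpha$ is connected and meets $\supp\Lambda$, and that
$\mu=\Lambda-\alpha$ is dominant. Then $\mu\in\wt(\Lambda)$ by
Lemma~\ref{lem:weights}(2), and
\[
 2\df(\mu)=(\Lambda\mid\alpha)+(\mu\mid\alpha)>0.
\]
For admissible $X$, take $\alpha=\gamma_X$. Its support meets
$\supp\Lambda$ by \eqref{eq:table}.

For affine $X$ with $t=\dist(J,\supp\Lambda)<\infty$, choose a shortest
path $j_0,\dots,j_t$ with $j_0\in\supp\Lambda$ and $j_t\in J$. Take
\[
 \alpha=\gamma_X+\nu_{j_0}+\dots+\nu_{j_{t-1}}.
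\]
Then $\pair{h_j}\alpha\le0$ for $j\in J$ and for $j\notin\supp\alpha$.
For $0<s<t$, the vertex $j_s$ has two neighbours in $\supp\alpha$, so
$\pair{h_{j_s}}\alpha\le0$. If $t>0$, then
$\pair{h_{j_0}}\alpha\le1\le\ell_{j_0}$. Thus $\Lambda-\alpha$ is
dominant, and $\hgt\alpha=\hgt\gamma_X+t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semisimple}]
Write $N=N(\Lambda)$, and let $\mathcal D$ be the set of depths of weights
of positive defect. By Proposition~\ref{prop:first}, we may assume that
$N<\infty$, and then $N=\min\mathcal D$.

Start from a weight of positive defect and depth $N$. As long as the
current weight $\lambda$ has $\pair{h_i}\lambda>0$ for some $i$, replace
it by $\lambda-\nu_i$. By Lemma~\ref{lem:weights}(1) and
\eqref{eq:def-step}, all weights obtained belong to $\wt(\Lambda)$ and
have positive defect.

Suppose that the process stops at $\lambda=\Lambda-\beta$. Then
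$\pair{h_i}\beta\ge\ell_i\ge0$ for all $i\in I$. Hence $\supp\beta$
contains $\supp\Lambda$ and is a union of connected components of $I$.
Each of these components meets $\supp\Lambda$ by
Lemma~\ref{lem:weights}(2), so it is of finite type by
\cite[Theorem~4.3]{Kac}. Thus the process can stop only if $\Lambda$ is of
finite type.

\smallskip\noindent\textbf{Case 1: $\Lambda$ is not of finite type.}
The process never stops, so $\mathcal D=\{n\mid n\ge N\}$.

\smallskip\noindent\textbf{Case 2: $\Lambda$ is of finite type.}
Discard the components that miss $\supp\Lambda$, and let $\rho^\vee$ be
half the sum of the positive coroots. Put $H=H(\Lambda)$. The depth of a
weight $\lambda$ is $H/2-\pair{\rho^\vee}\lambda$. The longest element of
$W$ preserves defects and changes the sign of $\pair{\rho^\vee}\lambda$.
So $\mathcal D$ is stable under $n\mapsto H-n$, and
$\mathcal D\subseteq[N,H-N]$. Since $\wt(\Lambda)$ is finite, the process
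stops. It does so at an antidominant weight, whose depth is at least
$H/2$. Hence $\mathcal D$ contains every integer in $[N,H/2]$. By
symmetry, it consists of all integers in $[N,H-N]$.
\end{proof}

\begin{example}
Let $I=\{0,\dots,e\}$ be of type $D_{e+1}^{(2)}$ with $e\ge2$, so that
$a_{01}=a_{e,e-1}=-2$, and let $\Lambda\ne0$. The weak subdiagrams are $I$
itself and intervals of type $A$ or $B$. Hence $N(\Lambda)$ is the least
of the following numbers:
\begin{itemize}
\item $e+1$;
\item $1$, if some $\ell_i\ge2$;
\item $j-i+1$, for $i<j$ in $\supp\Lambda$;
\item $i+1$ and $e-i+1$, for $i\in\supp\Lambda$ with $0<i<e$.
\end{itemize}
The inequality $n<N(\Lambda)$ gives the bounds of \cite[\S6]{LS} in this
type.
\end{example}

\begin{example}
Let $I$ be of type $E_k$ with $k\ge8$, and let $\Lambda$ be the
fundamental weight at the end of the longest arm. For $k=8$, the only
admissible subdiagram is $I$, so $N(\Lambda)=29$. Since $H(\Lambda)=58$,
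the algebra $R^\Lambda_n$ is semisimple exactly when $n\ne29$.

For $k\ge9$ there is no admissible subdiagram. The only affine subdiagram
is $E_8^{(1)}$, which has Coxeter number $30$ and lies at distance $k-9$
from $\supp\Lambda$. So $R^\Lambda_n$ is semisimple exactly when
$n\le k+20$.
\end{example}

\section{Cyclotomic Hecke--Clifford superalgebras}\label{sec:HC}

Assume that $\operatorname{char}\K\ne2$, and fix $q\in\K^\times$ with
$q^4\ne1$. The affine Hecke--Clifford superalgebra of rank $n$ has even
generators $T_1,\dots,T_{n-1}$, $X_1^{\pm1},\dots,X_n^{\pm1}$ and odd
generators $C_1,\dots,C_n$, with the relations of \cite[\S2-d]{BK1}. Put
$\mathtt q(u)=2(qu+(qu)^{-1})/(q+q^{-1})$. As in \cite[\S5.2]{LS}, let
\[
 f(X)=(X-1)^a(X+1)^b\prod_{j=1}^m\bigl(X+X^{-1}-\mathtt q(Q_j)\bigr)
\]
be nonconstant, where $Q_j\in\K^\times$ and
$(a,b)\in\{(0,0),(1,0),(1,1)\}$. The quotient by the ideal generated by
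$f(X_1)$ is $\cH^f(n)$. Its \emph{superblocks} are the summands cut out by
the primitive idempotents of its even center.

Let $I_f$ be the set of scalars $\mathtt q(uq^{2t})$ with $t\in\Z$. Here
$u$ runs over the $Q_j$, together with $1$ if $a=1$ and $-1$ if $b=1$.
This set carries a Cartan superdatum whose odd vertices are those equal to
$\pm2$. Each connected component is affine or infinite; see
\cite[\S4.4]{KKT} and \cite[\S5.4]{LS}. For $w=x+x^{-1}\in I_f$, the
integer $\pair{h_w}{\Lambda_f}$ is the order of vanishing of $f$ at $x$.

The coefficients of the polynomial $\prod_k(t-X_k-X_k^{-1})$ are even and
central. For $\alpha=\sum_wc_w\nu_w$ of height $n$, let $\cH^f_\alpha$ be
the summand of $\cH^f(n)$ on which their generalized eigenvalues are the
coefficients of $\prod_w(t-w)^{c_w}$. Let $\mathcal C_\alpha$ be the
Clifford superalgebra on $\sum_{w\text{ odd}}c_w$ odd generators.

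\begin{prop}\cite[Theorem~3.13, Corollary~4.8]{KKT}\label{prop:KKT}
We have $\cH^f(n)=\bigoplus_{\hgt\alpha=n}\cH^f_\alpha$. For each $\alpha$
there is an even idempotent $e^\dagger\in\cH^f_\alpha$ such that
\[
 \cH^f_\alpha e^\dagger\cH^f_\alpha=\cH^f_\alpha,\qquad
 e^\dagger\cH^f_\alpha e^\dagger\cong R^{\Lambda_f}_\alpha\otimes\mathcal C_\alpha
\]
as superalgebras, where $\otimes$ is the supertensor product.
\end{prop}

This formulation is taken from \cite[\S\S5.3, 5.5]{LS}.

\begin{proof}[Proof of Theorem~\ref{thm:HC}]
(1) By Propositions~\ref{prop:KKT} and \ref{prop:KKO}, $\cH^f_\alpha\ne0$
exactly when $\Lambda_f-\alpha\in\wt(\Lambda_f)$. Assume that this holds,
and let $p\in\cH^f_\alpha$ be an even central idempotent. Then
$pe^\dagger$ lies in the supercenter of
$R^{\Lambda_f}_\alpha\otimes\mathcal C_\alpha$.

The supercenter of $\mathcal C_\alpha$ is $\K$. So an element that
supercommutes with $1\otimes\mathcal C_\alpha$ lies in
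$R^{\Lambda_f}_\alpha\otimes1$, and the supercenter of the tensor product
is $Z_{\Lambda_f-\alpha}\otimes1$. This algebra is local by
Theorem~\ref{thm:blocks}. Hence $pe^\dagger=0$ or $(1-p)e^\dagger=0$.
Since $e^\dagger$ generates $\cH^f_\alpha$ as a two-sided ideal, $p=0$ or
$p=1$. Thus $\cH^f_\alpha$ is a superblock. The statement about symmetric
polynomials follows from the definition of $\cH^f_\alpha$.

(2) As an ordinary algebra, $R^{\Lambda_f}_\alpha\otimes\mathcal C_\alpha$
is obtained from $R^{\Lambda_f}_\alpha$ by repeatedly forming skew group
algebras with a group of order $2$. Since $2$ is invertible, it is
semisimple exactly when $R^{\Lambda_f}_\alpha$ is. By
Proposition~\ref{prop:KKT}, the same is true of $\cH^f_\alpha$. A
superblock is semisimple exactly when it is a simple superalgebra. The
first assertion now follows from Proposition~\ref{prop:defect}. The second
follows from Theorem~\ref{thm:semisimple}, because $\Lambda_f$ is not of
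finite type.
\end{proof}

\begin{rem}\label{rem:degenerate}
For cyclotomic Sergeev superalgebras, the analogue of
Proposition~\ref{prop:KKT} is provided by \cite[\S5]{KKT}. The squares
$x_k^2$ of the polynomial generators take the place of $X_k+X_k^{-1}$. The
proof of Theorem~\ref{thm:HC}(1) then applies without change. At every
level, two simple supermodules lie in the same superblock if and only if
the symmetric polynomials in $x_1^2,\dots,x_n^2$ act on them by the same
scalars.
\end{rem}

\begin{thebibliography}{HMSW}

\bibitem[Br]{Br} J.~Brundan, \emph{Centers of degenerate cyclotomic Hecke
algebras and parabolic category $\mathcal O$}, Represent. Theory 12 (2008).

\bibitem[BE]{BE} J.~Brundan and A.~Ellis, \emph{Super Kac--Moody
2-categories}, Proc. Lond. Math. Soc. 115 (2017).

\bibitem[BK1]{BK1} J.~Brundan and A.~Kleshchev, \emph{Hecke--Clifford
superalgebras, crystals of type $A_{2l}^{(2)}$ and modular branching rules
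for $\widehat S_n$}, Represent. Theory 5 (2001).

\bibitem[BK2]{BK2} J.~Brundan and A.~Kleshchev, \emph{Odd Grassmannian
bimodules and derived equivalences for spin symmetric groups},
arXiv:2203.14149.

\bibitem[CL]{CL} S.~Cautis and A.~Lauda, \emph{Implicit structure in
2-representations of quantum groups}, Selecta Math. 21 (2015).

\bibitem[CR]{CR} J.~Chuang and R.~Rouquier, \emph{Derived equivalences for
symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math.
167 (2008).

\bibitem[Hu]{Hu} J.~Hu, \emph{On the centers of cyclotomic quiver Hecke
algebras}, arXiv:1707.02534.

\bibitem[HMSW]{HMSW} J.~Hu, A.~Mathas, L.~Shi and B.~Webster, \emph{The
center conjecture for cyclotomic Hecke algebras and cohomology of quiver
varieties}, arXiv:2610.25101.

\bibitem[HS]{HS} J.~Hu and L.~Shi, \emph{Piecewise dominant sequences and
the cocenter of the cyclotomic quiver Hecke algebras}, arXiv:2206.05953.

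\bibitem[Kac]{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, third
edition, Cambridge University Press, 1990.

\bibitem[KKO1]{KKO1} S.-J.~Kang, M.~Kashiwara and S.-j.~Oh,
\emph{Supercategorification of quantum Kac--Moody algebras}, Adv. Math.
242 (2013).

\bibitem[KKO2]{KKO2} S.-J.~Kang, M.~Kashiwara and S.-j.~Oh,
\emph{Supercategorification of quantum Kac--Moody algebras II}, Adv. Math.
265 (2014).

\bibitem[KKT]{KKT} S.-J.~Kang, M.~Kashiwara and S.~Tsuchioka, \emph{Quiver
Hecke superalgebras}, J. Reine Angew. Math. 711 (2016).

\bibitem[Kas]{Kas} M.~Kashiwara, \emph{Biadjointness in cyclotomic
Khovanov--Lauda--Rouquier algebras}, Publ. Res. Inst. Math. Sci. 48 (2012).

\bibitem[LS]{LS} S.~Li and L.~Shi, \emph{Frobenius forms and
semisimplicity of cyclotomic quiver Hecke superalgebras},
arXiv:2610.29403.

\bibitem[LM]{LM} S.~Lyle and A.~Mathas, \emph{Blocks of cyclotomic Hecke
algebras}, Adv. Math. 216 (2007).

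\bibitem[Mat]{Mat} A.~Mathas, \emph{Cyclotomic quiver Hecke algebras of
type A}, arXiv:1310.2142.

\bibitem[Ri]{Ri} C.~M.~Ringel, \emph{Tame algebras and integral quadratic
forms}, Lecture Notes in Math. 1099, Springer, 1984.

\bibitem[Roy]{Roy} K.~Roy, \emph{Lattice of dominant weights of affine
Kac--Moody algebras}, arXiv:2008.04173.

\bibitem[Ru]{Ruff} O.~Ruff, \emph{Centers of cyclotomic Sergeev
superalgebras}, J. Algebra 331 (2011).

\bibitem[SVV]{SVV} P.~Shan, M.~Varagnolo and E.~Vasserot, \emph{On the
center of quiver Hecke algebras}, Duke Math. J. 166 (2017).

\bibitem[Shi]{Shi} L.~Shi, \emph{On the semisimplicity and Schur elements
of (super)symmetric superalgebras}, arXiv:2605.04745.

\bibitem[Sp]{Sp} L.~Speyer, \emph{On the semisimplicity of the cyclotomic
quiver Hecke algebra of type C}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem[St]{St} J.~Stembridge, \emph{The partial order of dominant
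weights}, Adv. Math. 136 (1998).

\end{thebibliography}

\end{document}
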